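\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Corollary}{Corollary}[section]
\newtheorem{Remark}{Remark}[section]
\newcommand{\e}{\varepsilon}
\newcommand{\T}{\mathbb T^d}
\newcommand{\Id}{\mathbb I}
\newcommand{\cA}{\mathcal A}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cN}{\mathcal N}
\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}
\newcommand{\Xa}{X^{\rm app}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title{Sharp interface limit for the compressible Navier--Stokes--Korteweg system in several dimensions}
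\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We justify the sharp interface limit of the compressible Navier--Stokes--Korteweg system on $\T$, $d\ge2$, when the capillarity $\e^2$ vanishes at fixed Reynolds and Mach numbers. The pressure may be that of van der Waals, and the viscosities and the capillarity may depend on the density. Every smooth solution of the two-phase compressible Navier--Stokes free boundary problem, of any size and on any compact interval of existence, is the limit of smooth Korteweg flows with well-prepared data. The rates are $\e$ for the velocity in $L^\infty$ and $\e^{1/p}$ for the density in $L^p$, and both are optimal. The density inside the interface solves a nonlinear parabolic equation, which determines the surface tension and the evaporated mass at order $\e$. The proof combines correctors of all orders with a Lagrangian stability estimate that is uniform in $\e$ and requires no spectral assumption.
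\end{abstract}

\noindent{\small\textbf{Keywords:} Navier--Stokes--Korteweg system, sharp interface limit, liquid--vapour flow, free boundary problem, internal layer.}

\noindent{\small\textbf{AMS Subject Classification (2020):} 35Q35, 35B25, 35R35, 76N10, 76T10.}

\section{Introduction}

Van der Waals \cite{vdW} described a liquid and its vapour as a single fluid whose density changes rapidly across a thin layer. Korteweg \cite{Kor} introduced the stress produced by such density gradients, and Dunn and Serrin \cite{DS} put it in a thermodynamically consistent form; see \cite{AMW} for a survey. At constant temperature, the density $\rho^\e$ and the velocity $u^\e$ obey the Navier--Stokes--Korteweg (NSK) system
\begin{equation}\label{nsk}
\left\{\begin{aligned}
&\rho^\e_t+\dv(\rho^\e u^\e)=0,\\
&\rho^\e(u^\e_t+u^\e\cdot\nabla u^\e)+\nabla P(\rho^\e)=\dv S(\rho^\e,\nabla u^\e)+\dv K^\e(\rho^\e),
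\end{aligned}\right.
\end{equation}
where $S(\rho,L)=\mu(\rho)(L+L^T)+\lambda(\rho)(\tr L)\Id$ and
\[
K^\e(\rho)=\e^2\Big[\Big(\rho\dv(\kappa\nabla\rho)+\tfrac12(\kappa-\rho\kappa')|\nabla\rho|^2\Big)\Id-\kappa\nabla\rho\otimes\nabla\rho\Big],\qquad \kappa=\kappa(\rho).
\]
The small parameter $\e$ is the width of the interface. For $\kappa=1$ the capillary force is $\e^2\rho\nabla\Delta\rho$.

We work on the torus $\T$, $d\ge2$. The functions $P,\mu,\lambda,\kappa$ are smooth on an interval $\cI=(0,\bar\rho)$, $\bar\rho\le\infty$. With $\nu:=2\mu+\lambda$, we assume
\begin{equation}\label{H1}
\kappa>0,\qquad \inf_{\cI}\mu>0,\qquad 2\mu+d\lambda\ge0,
\end{equation}
\begin{equation}\label{H2}
\limsup_{\rho\to0}P<\infty,\qquad
\liminf_{\rho\to\infty}P>-\infty\ \text{ if }\bar\rho=\infty,\qquad
\lim_{\rho\to\bar\rho}\frac P\nu=+\infty\ \text{ if }\bar\rho<\infty .
\end{equation}
Note that $\nu\ge\mu$. The pressure need not be monotone. In particular, the van der Waals law $P=c_1\rho/(\bar\rho-\rho)-c_2\rho^2$ with bounded viscosities satisfying \eqref{H1} is allowed at every temperature.

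A basic question about \eqref{nsk} is whether its solutions converge, as $\e\to0$, to a two-phase flow with a sharp interface. For equilibria this is well understood, see Modica \cite{Mod} and Hermsd\"orfer, Kraus and Kr\"oner \cite{HKK}. Planar travelling waves have been studied since Slemrod \cite{Sle}; see \cite{CLSW} for recent results on their singular limits. For general motions, Dreyer, Giesselmann, Kraus and Rohde \cite{DGKR} obtained interface conditions by formal matched expansions. Abels, Daube, Kraus and Kr\"oner \cite{ADKK} passed to the limit in a low Mach number scaling, under the assumption that an energy functional converges. Rigorous expansions are available for phase field models of Allen--Cahn type, from de Mottoni and Schatzman \cite{dMS} to the recent work \cite{AFLM} on incompressible two-phase flow. They rely on a spectral estimate for the equilibrium profile.

The same limit has been studied under the name of vanishing capillarity. Bian, Yao and Zhu \cite{BYZ} treated small smooth perturbations of a constant state in $\mathbb R^3$. Ling, Wen and Zhao \cite{LWZ} obtained optimal rates for the density for large smooth solutions on an interval, where layers appear in the density gradient at the walls. In both cases the limit density is continuous. Burtea and Haspot \cite{BH} asked whether Navier--Stokes flows with discontinuous density are limits of capillary flows. They proved this in one dimension, for degenerate viscosities and a capillarity tied to the viscosity. For related limits in strain-gradient viscoelasticity, see \cite{AST}.

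We know of no convergence proof in dimension $d\ge2$ whose limit is a compressible flow with a phase interface. We give one here, at fixed viscosity and pressure law. The limit is the two-phase problem
\begin{equation}\label{ns}
\left\{\begin{aligned}
&\rho_t+\dv(\rho u)=0,\quad \rho(u_t+u\cdot\nabla u)=\dv\sigma,\quad \sigma=S(\rho,\nabla u)-P(\rho)\Id &&\text{in }\Omega^\pm(t),\\
&[u]=0,\qquad[\sigma N]=0,\qquad V=u\cdot N&&\text{on }\Gamma(t).
\end{aligned}\right.
\end{equation}
Here $\Gamma(t)$ separates the phases $\Omega^\pm(t)$, $N$ is its unit normal, $V$ is its normal velocity, and $[\,\cdot\,]$ denotes the jump. For the solvability of problems of this type, see \cite{Tani,Hoff,JTW,Zod}. We take a smooth solution as given.

Sections \ref{s:layer}--\ref{s:ideas} contain the layer equation, the well-posedness statements, the main result, the error system and an outline of the method. Section \ref{s:prelim} collects auxiliary results, and the main theorem is proved in Section \ref{s:proof}. The layer equation and the correctors are derived in Appendix \ref{app}.

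\subsection*{Notation}

\noindent(1) $(\nabla u)_{ij}=\partial_ju_i$, the divergence of a matrix is taken row by row, and $|\curl p|^2=\sum_{i<j}|\partial_ip_j-\partial_jp_i|^2$. We write $\|\cdot\|=\|\cdot\|_{L^2(\T)}$ and $\langle z\rangle=\sqrt{1+z^2}$.\\[1mm]
(2) Let $\Theta'=\sqrt\kappa$, $h(\rho)=\rho\sqrt{\kappa(\rho)}$ and $q=\e\nabla\Theta(\rho)$. Then
\[
K^\e=\big(h\,\e\dv q+\tfrac12|q|^2\big)\Id-q\otimes q .
\]
(3) The initial interface $\Gamma$ is a smooth closed hypersurface, possibly disconnected, with $\T\setminus\Gamma=\Omega^+\cup\Omega^-$ and $\partial\Omega^\pm=\Gamma$. We fix $\phi\in C^\infty(\T)$ with $\pm\phi>0$ in $\Omega^\pm$, equal to the signed distance on a tubular neighbourhood $\{|\phi|<2\delta\}$ of $\Gamma$. There $n=\nabla\phi$, and $\pi$ is the projection onto $\Gamma$. The cut-off $\chi$ is supported in this neighbourhood and equals $1$ on $\{|\phi|\le\delta\}$. \emph{Piecewise smooth} means $C^\infty$ on each of the sets $[0,T]\times\overline{\Omega^\pm}$.\\[1mm]
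(4) A \emph{profile} is a smooth function $f$ of $z\in\mathbb R$ and of parameters in a compact set, with the following property. There are smooth functions $f^\pm$ of the parameters such that all derivatives of $f-f^\pm$ are $O(|z|^{-j})$ as $z\to\pm\infty$, for every $j$, uniformly in the parameters. The space of profiles with parameters $(t,s)\in[0,T]\times\Gamma$ is denoted by $\cS$.\\[1mm]
(5) The positive constants $c$ and $C$ are independent of $\e\in(0,1]$.

\subsection{The interface layer equation}\label{s:layer}

We call $(\rho,u)$ a \emph{smooth solution} of \eqref{ns} on $[0,T]$ if the following holds. Its flow $X^0(t,y)$, with $X^0(0,y)=y$, is a piecewise smooth family of bi-Lipschitz homeomorphisms of $\T$ with $\det\nabla X^0>0$. The function $\rho\circ X^0$ is piecewise smooth, with values in a compact subset of $\cI$. Thus $\Gamma(t)=X^0(t,\Gamma)$ and $\rho\circ X^0=\rho(0)/\det\nabla X^0$.

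For $s\in\Gamma$, define $a(t,s)>0$, the unit normal $N(t,s)$, the matrix $A(t,s)$ and the vector $\tau(t,s)$ by
\begin{equation}\label{geom}
(\cof\nabla X^0)n=aN,\qquad A=\nabla u\,(\Id-N\otimes N),\qquad \tau=\sigma N,
\end{equation}
where $\nabla u$ and $\sigma$ are evaluated at $X^0(t,s)$. These quantities are the same on both sides of the interface. The factor $a$ is the stretching of area, $\tr A$ is the surface divergence of $u$, and $\tau$ is the traction.

The initial jump may be smoothed in an arbitrary way at scale $\e$. Let $\mathbf r(y,z)$ be any profile with parameter $y\in\T$, with values in a compact subset of $\cI$, such that $\mathbf r^\pm=\rho(0)$ in $\Omega^\pm$. Put
\begin{equation}\label{rho0}
\rho_0^\e(y)=\mathbf r\big(y,\phi(y)/\e\big),\qquad R_0(s,z)=\mathbf r(s,z)\quad(s\in\Gamma).
\end{equation}
For example, one may extend the two initial densities to $\T$ and interpolate between them by $\frac12(1+\tanh z)$.

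The density $R(t,s,z)$ of the particle that starts at $s+\e zn(s)$ will be shown to satisfy, to leading order,
\begin{equation}\label{layer}
\left\{\begin{aligned}
&\frac{\nu(R)}R\,R_t=\mathcal C[R]-P(R)-2\mu(R)\tr A-\tau\cdot N,\qquad R|_{t=0}=R_0,\\
&\mathcal C[R]:=h(R)\,\partial_\zeta^2\Theta(R)-\tfrac12\big(\partial_\zeta\Theta(R)\big)^2,\qquad \partial_\zeta:=\frac{aR}{R_0}\,\partial_z .
\end{aligned}\right.
\end{equation}
The variable $\zeta$ measures the current distance across the layer in units of $\e$. Equation \eqref{layer} says that the normal stress is constant across the layer. It is a parabolic equation on the line, in which $s$ is a parameter.

\subsection{Well-posedness}

The next two statements are proved in Section \ref{s:prelim}. For the first one, compare \cite{HL,DD,Kot}.

\begin{Proposition}\label{p:local}
Assume \eqref{H1} and fix $\e>0$. For smooth data with density in $\cI$, system \eqref{nsk} has a unique smooth solution on a maximal interval $[0,T^\e)$. If $\rho^\e$ stays in a compact subset of $\cI$ and $(\nabla\rho^\e,u^\e)$ stays bounded in $H^k$ on $[0,T^\e)$ for some $k>d/2+2$, then $T^\e=\infty$.
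\end{Proposition}

\begin{Proposition}\label{p:layer}
Assume \eqref{H1}--\eqref{H2}, and let $(\rho,u)$ be a smooth solution of \eqref{ns} on $[0,T]$. Then \eqref{layer} has a unique solution $R\in\cS$ with values in a compact subset of $\cI$. Its limits $R^\pm(t,s)$ are the two traces of $\rho(t)$ at $X^0(t,s)$.
\end{Proposition}

\subsection{Main result}

\begin{Theorem}\label{main}
Assume \eqref{H1}--\eqref{H2}. Let $(\rho,u)$ be a smooth solution of \eqref{ns} on $[0,T]$, and let $\rho_0^\e$ be given by \eqref{rho0}. There exist an integer $m_0=m_0(d)$, a number $\e_0>0$ and smooth fields $u_0^\e$ with $\|u_0^\e-u(0)\|_{L^\infty}\le C\e$ such that the following holds. For $0<\e\le\e_0$ and all smooth data with
\begin{equation}\label{data}
\|\rho^\e(0)-\rho_0^\e\|_{C^{m_0}}+\|u^\e(0)-u_0^\e\|_{C^{m_0}}\le\e^{m_0},
\end{equation}
the solution of \eqref{nsk} exists on $[0,T]$. With $X^\e$ its flow, we have for all $t\in[0,T]$ and $j\ge1$
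\begin{gather}
\|X^\e-X^0\|_{L^\infty}+\|u^\e-u\|_{L^\infty}\le C\e,\label{m1}\\
|\rho^\e-\rho|+|\nabla u^\e-\nabla u|\le C_j\Big(\e+\big\langle\dist(x,\Gamma(t))/\e\big\rangle^{-j}\Big),\qquad x\notin\Gamma(t),\label{m2}\\
\big|\rho^\e\big(t,X^\e(t,s+\e zn(s))\big)-R(t,s,z)\big|\le C\e\langle z\rangle,\qquad s\in\Gamma,\ |z|\le\delta/\e .\label{m3}
\end{gather}
In particular, $\|\rho^\e-\rho\|_{L^p}+\|\nabla u^\e-\nabla u\|_{L^p}\le C\e^{1/p}$ for $1\le p<\infty$.

The rates are optimal. If $\rho(t)$ jumps at some point of $\Gamma(t)$, then $\|\rho^\e(t)-\rho(t)\|_{L^p}\ge c\e^{1/p}$ for small $\e$. If $\nabla u(t)$ jumps at some point, then $\|u^\e(t)-u(t)\|_{L^\infty}\ge c\e$ for small $\e$.
\end{Theorem}

Surface tension and phase change do not appear in \eqref{ns}. They are of order $\e$, and both are determined by $R$.

\begin{Corollary}\label{cor}
In the setting of Theorem \ref{main}, the following statements hold for $t\in[0,T]$.

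\noindent{\rm(i)} For every smooth divergence-free field $\Phi$,
\[
\int_{\T}\dv K^\e\cdot\Phi\,dx=-\e\int_{\Gamma(t)}\gamma\,\dv_{\Gamma(t)}\Phi\,dS+O(\e^2),\qquad
\gamma\big(t,X^0(t,s)\big)=a\int_{\mathbb R}\frac{R\,\kappa(R)}{R_0}\,R_z^2\,dz .
\]
{\rm(ii)} Suppose that $\psi\in C^\infty(\cI)$ equals $1$ near the compact range of $\rho\circ X^0$ on $[0,T]\times\overline{\Omega^+}$, and $0$ near its range on $[0,T]\times\overline{\Omega^-}$. Then the mass gained by the phase $+$ is
\[
\int_{\T}\rho^\e\psi(\rho^\e)\,dx\,\Big|_0^t=\e\int_\Gamma\int_{\mathbb R}\big(\psi(R(t,s,z))-\psi(R_0(s,z))\big)R_0(s,z)\,dz\,ds+O(\e^2).
\]
\end{Corollary}

\begin{Remark}
No smallness is required of the solution, of the density jump or of $T$, and the phases may be metastable. The initial density profile is arbitrary, but the initial velocity is prepared. The proof also gives an expansion of $X^\e$ to any order, provided that $m_0$ is increased and $u_0^\e$ is chosen accordingly. Regimes in which the viscosity or the Mach number vanishes with $\e$ are not considered here.
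\end{Remark}

\begin{Remark}
Maxwell's rule is not a condition of the limit problem. Let $\Gamma$ be arbitrary, $u=0$, and $\rho=\rho^\pm$ constant in $\Omega^\pm$, with $P(\rho^\pm)=P_*$. This solves \eqref{ns} for all times, and \eqref{layer} becomes $\nu R_t/R=\mathcal C[R]-P(R)+P_*$. Since $\mathcal C[R]\,\partial_\zeta R/R^2=\partial_\zeta\big((\partial_\zeta\Theta(R))^2/2R\big)$, a stationary layer can exist only if $\int_{\rho^-}^{\rho^+}(P(r)-P_*)r^{-2}dr=0$. Theorem \ref{main} applies whether or not this equal-area condition holds.
\end{Remark}

\subsection{Error system}\label{s:error}

We use Lagrangian coordinates. Let $\varrho(y)$ be a reference density, and let $X(t,\cdot)$ be diffeomorphisms of $\T$ with $X-y$ periodic. Put $F=\nabla X$ and $J=\det F$, and define functions of $(t,y)$ by
\[
\hat\rho=\varrho/J,\qquad \hat q=\e F^{-T}\nabla\Theta(\hat\rho),
\]
\[
\hat\sigma=S(\hat\rho,F_tF^{-1})+\Big(h(\hat\rho)\tr\big(\e\nabla\hat q\,F^{-1}\big)+\tfrac12|\hat q|^2-P(\hat\rho)\Big)\Id-\hat q\otimes\hat q,
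\]
\begin{equation}\label{lag}
\cT[X]=\hat\sigma\cof F,\qquad\cN[X]=\varrho X_{tt}-\dv\cT[X].
\end{equation}
By Piola's identity, the flow of a solution of \eqref{nsk} satisfies $\cN[X^\e]=0$ with $\varrho=\rho^\e(0)$. The stress $\cT[X]$ is a smooth function, independent of $\e$, of
\begin{equation}\label{jet}
(\varrho,\ \e\nabla\varrho,\ \e^2\nabla^2\varrho,\ F,\ \e\nabla F,\ \e^2\nabla^2F,\ F_t).
\end{equation}
We write $\cT'[X]Y$ for its derivative with respect to $X$ in the direction $Y$.

Let $\cA$ be the set of families, defined for small $\e$, of the form
\[
f(t,y)=\mathbf f\big(t,y,\e,\phi(y)/\e\big),
\]
where $\mathbf f$ is a profile with parameters $(t,y,\e)\in[0,T]\times\T\times[0,1]$. The \emph{outer part} and the \emph{inner part} of $f$ are
\[
f^{\rm o}(t,y)=\mathbf f^\pm(t,y,0)\quad(y\in\Omega^\pm),\qquad f^{\rm i}(t,s,z)=\mathbf f(t,s,0,z)\quad(s\in\Gamma).
\]
They are the limits of $f(t,y)$ and of $f(t,s+\e zn(s))$ as $\e\to0$, so they do not depend on the choice of $\mathbf f$. The function $f^{\rm o}$ is piecewise smooth, and its traces on $\Gamma$ are the limits of $f^{\rm i}\in\cS$ as $z\to\pm\infty$. Finally, let $\cA^1=\{f\in\cA:\nabla f\in\cA\}$. The following result is proved in Appendix \ref{app}.

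\begin{Proposition}\label{p:app}
Under the assumptions of Theorem \ref{main}, let $\varrho=\rho_0^\e$. For every $k\ge1$ there is $\Xa\in y+\cA^1$ with $\Xa(0,y)=y$ such that
\[
\|\cN[\Xa]\|_{L^\infty}\le C\e^k,\qquad\|\Xa-X^0\|_{L^\infty}+\|\Xa_t-X^0_t\|_{L^\infty}\le C\e
\]
on $[0,T]$. Moreover, $(\nabla\Xa)^{\rm o}=\nabla X^0$, and the fields $J,\hat\rho,\hat q$ of $\Xa$ have inner parts $R_0/R$, $R$ and $N\partial_\zeta\Theta(R)$.
\end{Proposition}

For $\varrho=\rho^\e(0)$, the error $Y=X^\e-\Xa$ solves
\begin{equation}\label{err}
\left\{\begin{aligned}
&\varrho Y_{tt}-\dv\big(\cT'[\Xa]Y\big)=-\cN[\Xa]+\dv Q,\qquad Y(0)=0,\\
&Q:=\cT[\Xa+Y]-\cT[\Xa]-\cT'[\Xa]Y .
\end{aligned}\right.
\end{equation}

\subsection{Difficulties and main ideas}\label{s:ideas}

The density gradient is of order $1/\e$ in a region where the velocity error does not vanish, and $P'$ may be negative there. A direct Eulerian energy estimate therefore gives a growth factor $e^{Ct/\e}$ or worse. The usual spectral estimate is not available, since the layer is not near equilibrium.

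We compare the two flows particle by particle. Lagrangian coordinates are a familiar tool for rough densities, see \cite{Dan}. In one-dimensional viscoelasticity, the reduction of the stress law to an evolution equation for the strain goes back to \cite{AB,Pego}. In our setting these coordinates fix the interface, and all coefficients of the linearized stress are bounded. The variation of the pressure is then controlled by the gradient of the displacement, whatever the sign of $P'$.

The capillary term remains. Its linearization contains second derivatives of the displacement that the energy does not control. We collect them in one field $p$, the variation of $-q$ at a fixed particle. The curl of $\e p$ turns out to be of lower order. Testing the momentum equation with $\e p$ then gives dissipation for the whole of $\e\nabla p$. Dissipative estimates of this kind for the density are classical at fixed capillarity \cite{HL,DD}, and one that is uniform in the capillarity was proved in one dimension in \cite{LWZ}.

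Higher derivatives are only bounded by negative powers of $\e$. As in \cite{dMS,Gues}, this loss is compensated by an approximate solution of very high order.

\section{Preliminaries}\label{s:prelim}

The class $\cA$ is an algebra, stable under $\partial_t$ and $\e\nabla$. Taking outer or inner parts commutes with products and with $\partial_t$, and
\[
(\e\nabla f)^{\rm o}=0,\qquad(\e\nabla f)^{\rm i}=\partial_zf^{\rm i}\otimes n .
\]
Directly from the definition,
\begin{equation}\label{pt}
|f-f^{\rm o}|\le C_j\big(\e+\langle\phi/\e\rangle^{-j}\big),\qquad|f(t,s+\e zn)-f^{\rm i}(t,s,z)|\le C\e\langle z\rangle\quad(|z|\le\delta/\e).
\end{equation}
Hence, for small $\e$, the values of $f$ lie in any given neighbourhood of the closure of the values of $f^{\rm o}$ and $f^{\rm i}$. If $\Psi$ is smooth in such a neighbourhood, then $\Psi(f)\in\cA$, as one sees by cutting off $\Psi$.

We put $\mathcal R=\cA+\dv\cA$. For a continuous piecewise smooth field $Y$, we write $\nabla_\Gamma Y=\nabla Y(\Id-n\otimes n)$ on $\Gamma$; this is the same on both sides.

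\begin{Lemma}\label{l:calc}
{\rm(a)} If $f\in\cA$, $f^{\rm o}=0$ and $f^{\rm i}=0$, then $f\in\e\cA$.

\noindent{\rm(b)} Let $g,G\in\cA$. If $g^{\rm o}=\dv G^{\rm o}$ in $\Omega^\pm$ and $G^{\rm i}n$ is independent of $z$, then $g-\dv G\in\e\mathcal R$.

\noindent{\rm(c)} Let $Y^0$ be continuous and piecewise smooth. Let $b\in\cS$, and suppose that $b^\pm$ are the two traces of $\partial_nY^0$. Suppose that $Y^0$ and $b$ vanish at $t=0$. Then there is $Y\in\cA^1$, vanishing at $t=0$, such that
\[
|Y-Y^0|+|Y_t-Y_t^0|\le C\e,\qquad(\nabla Y)^{\rm o}=\nabla Y^0,\qquad(\nabla Y)^{\rm i}=\nabla_\Gamma Y^0+b\otimes n .
\]
\end{Lemma}

\begin{proof}
Fix a smooth function $\mathsf H$ with $\mathsf H(z)=0$ for $z\le-1$ and $\mathsf H(z)=1$ for $z\ge1$.

(a) Modulo $\e\cA$, we may assume that $\mathbf f$ does not depend on the parameter $\e$. It vanishes for $y\in\Gamma$, so $\mathbf f=\phi\,\mathbf g$ for a profile $\mathbf g$, and $\mathbf g^\pm=0$ in $\Omega^\pm$. At $z=\phi/\e$, the functions $\mathsf H\mathbf g^+$ and $(1-\mathsf H)\mathbf g^-$ vanish unless $|z|\le1$. We may therefore cut them off in $z$, which replaces $\mathbf g$ by a profile with zero limits. Then $z\mathbf g$ is a profile, and $f=\e z\mathbf g$ at $z=\phi/\e$.

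(b) Let $f=g-\dv G$. The family $\e f\in\cA$ has outer part $0$ and inner part $-\partial_z(G^{\rm i}n)=0$. By (a), $f\in\cA$. Its outer part is $g^{\rm o}-\dv G^{\rm o}=0$, so $f^{\rm i}$ has zero limits and $B=\int_{-\infty}^zf^{\rm i}$ belongs to $\cS$. Put $G_1=\chi B(t,\pi y,\phi/\e)\otimes n\in\cA$. Then $f$ and $\e\dv G_1$ have the same outer and inner parts, and (a) gives $f\in\e\dv G_1+\e\cA$.

(c) Extend the restrictions of $Y^0$ to $\Omega^\pm$ to smooth fields $Y^\pm$ on $[0,T]\times\T$ that vanish at $t=0$. Then $Y^+-Y^-=\phi e$ with $e$ smooth, and $e=b^+-b^-$ on $\Gamma$. Put
\[
B=\int_{-\infty}^z\big(b-b^--(z'\mathsf H(z'))'e\big)\,dz'\in\cS,\qquad Y=Y^-+\mathsf H(\phi/\e)\,\phi e+\e\chi B(t,\pi y,\phi/\e).
\]
All the assertions follow by differentiation.
\end{proof}

\begin{Lemma}\label{l:par}
Let $\alpha_0,\alpha_1,\alpha_2,f\in\cS$ with $\alpha_2\ge c$. The problem
\[
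r_t=\alpha_2r_{zz}+\alpha_1r_z+\alpha_0r+f,\qquad r|_{t=0}=0,
\]
has a solution $r\in\cS$.
\end{Lemma}

\begin{proof}
Schauder theory \cite[Chapter IV]{LSU} gives a unique bounded solution, and all its derivatives in $(t,z)$ are bounded. Difference quotients in $s$ solve equations of the same type, so all derivatives in $(t,s,z)$ exist and are bounded.

Let $r^+$ solve $r^+_t=\alpha_0^+r^++f^+$ with $r^+(0)=0$. Then $r-r^+$ solves the given equation with $f$ replaced by $(\alpha_0-\alpha_0^+)r^++f-f^+$. Choose a smooth positive weight $\varpi_j$, equal to $1$ for $z\le0$ and to $z^{-j}$ for $z\ge1$. The new source is bounded by $C\varpi_j$, and $|\varpi_j'|+|\varpi_j''|\le C\varpi_j$. The maximum principle gives $|r-r^+|\le Ce^{Ct}\varpi_j$. Since $j$ is arbitrary, interpolation with the bounds on higher derivatives shows that all derivatives of $r-r^+$ decay rapidly as $z\to+\infty$. The other end is treated in the same way.
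\end{proof}

\begin{proof}[Proof of Proposition \ref{p:layer}]
Equation \eqref{layer} has the form
\[
R_t=\frac{a^2R^4\kappa(R)}{\nu(R)R_0^2}\,R_{zz}+\alpha R_z^2+\tilde\alpha R_z+R\,\mathcal G(t,s,R),\qquad\mathcal G=-\frac{P+2\mu\tr A+\tau\cdot N}{\nu},
\]
where $\alpha$ and $\tilde\alpha$ are smooth functions of $(t,s,R,R_0,\partial_zR_0)$. By \eqref{H1}--\eqref{H2}, $\mathcal G\ge-C$ for small $R$. For $R$ near $\bar\rho$, we have $\mathcal G\le C$ if $\bar\rho=\infty$, and $\mathcal G<0$ if $\bar\rho<\infty$. Thus $ce^{-Ct}$ is a subsolution for small $c$, and either $c^{-1}e^{Ct}$ or a constant close to $\bar\rho$ is a supersolution. We choose them so that they enclose $R_0$.

Truncate the coefficients outside a compact subinterval of $\cI$ that contains these barriers. We obtain a uniformly parabolic scalar equation with quadratic growth in $R_z$. It has a unique solution on $[0,T]\times\mathbb R$ with bounded derivatives of all orders \cite[Chapter V, \S8]{LSU}. By comparison, the solution stays between the barriers, so it solves \eqref{layer}. Its derivatives in $s$ are bounded, as in Lemma \ref{l:par}.

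On each side of $\Gamma(t)$ we have $\tau\cdot N=\nu\dv u-2\mu\tr A-P$. By the continuity equation, the traces $R^\pm$ of $\rho\circ X^0$ therefore solve $R^\pm_t=R^\pm\mathcal G(t,s,R^\pm)$. So $R-R^\pm$ solves a homogeneous linear parabolic equation with bounded coefficients, and its initial value decays rapidly as $z\to\pm\infty$. The weighted comparison in Lemma \ref{l:par} shows that $R\in\cS$, with limits $R^\pm$.
\end{proof}

We shall use the following form of Korn's inequality. Let $E_0$ be the trace-free symmetric part of $\nabla w$. By \eqref{H1}, $S(\rho,\nabla w):\nabla w\ge2\mu|E_0|^2$. On the torus, $\|E_0\|^2=\frac12\|\nabla w\|^2+(\frac12-\frac1d)\|\dv w\|^2$. Hence
\begin{equation}\label{korn}
\int_{\T}S(\rho,\nabla w):\nabla w\,dx\ge c\|\nabla w\|^2 .
\end{equation}

Define a piecewise smooth tensor $\mathbb A$ by
\[
\mathbb AE=S\big(\rho\circ X^0,E(\nabla X^0)^{-1}\big)\cof\nabla X^0 .
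\]
Changing variables in \eqref{korn} gives $\int\mathbb A\nabla v:\nabla v\,dy\ge c\|\nabla v\|^2$ for $v\in H^1(\T)$. On either side of $\Gamma$, the matrix $\mathbb A_{nn}:e\mapsto\mathbb A(e\otimes n)n$ is a positive multiple of $\mu\Id+(\mu+\lambda)N\otimes N$, so it is invertible.

\begin{Lemma}\label{l:trans}
Let the tensor $\mathbb B$, the vector $g$ and the matrix $G$ be piecewise smooth. There is a continuous piecewise smooth field $Y$ with $Y(0)=0$ such that $\Pi:=\mathbb A\nabla Y_t+\mathbb B\nabla Y+G$ satisfies
\begin{equation}\label{trans}
\rho(0)Y_{tt}+g=\dv\Pi\quad\text{in }\Omega^\pm,\qquad[\Pi n]=0\quad\text{on }\Gamma .
\end{equation}
\end{Lemma}

\begin{proof}
The value $Y_t(0)$ is not prescribed. We use this freedom to satisfy the compatibility conditions.

On each side of $\Gamma$, we look for a formal series $\sum_{j\ge1}\phi^jY_j(t,s)/j!$ that solves the equation and satisfies $\Pi n=0$ on $\Gamma$. The boundary condition for $j=1$, and the equation for $j\ge2$, prescribe $\mathbb A_{nn}\partial_tY_j+\mathbb B_{nn}Y_j$ in terms of the data and the preceding coefficients. We solve these ordinary differential equations on $[0,T]$ with $Y_j(0)=0$. By Borel's lemma, the two series are the Taylor series of a continuous piecewise smooth field that vanishes at $t=0$. After subtracting it, we may assume that $G=0$ and that $g$ vanishes to infinite order on $\Gamma$.

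Next, starting from $Y(0)=Y_t(0)=0$, the equation determines a formal series in $t$. Its coefficients vanish to infinite order on $\Gamma$, and so does its Borel sum. After subtracting this sum, we may also assume that $g$ vanishes to infinite order at $t=0$.

Since $\mathbb A$ is coercive, Galerkin's method gives a weak solution with zero data, with $v=Y_t\in L^2(0,T;H^1)$. The term $\mathbb B\nabla Y=\mathbb B\int_0^t\nabla v$ is handled by Gronwall's inequality. As $g$ is flat at $t=0$, the equation can be differentiated in time repeatedly, and $v\in C^\infty([0,T];H^1)$.

Let $\mathcal H^j=H^1(\T)\cap H^j(\Omega^+)\cap H^j(\Omega^-)$. Let $\mathsf E(t)(f,G')$ be the weak solution of $v-\dv(\mathbb A\nabla v+G')=f$ on $\T$. By the regularity theory for coercive transmission problems \cite[Chapter 4]{McL}, $\mathsf E(t)$ maps piecewise $H^j\times H^{j+1}$ boundedly into $\mathcal H^{j+2}$, and it depends smoothly on $t$. Suppose that $v\in C^\infty([0,T];\mathcal H^j)$, and put $f=v-\rho(0)v_t-g$. Then $Y$ solves the linear differential equation
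\[
Y_t=\mathsf E(t)(f,\mathbb B\nabla Y),\qquad Y(0)=0,
\]
which is uniquely solvable both in $H^1$ and in $\mathcal H^{j+2}$. Hence $v\in C^\infty([0,T];\mathcal H^{j+2})$, and the lemma follows by induction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:local}]
Regard $\vartheta=\Theta(\rho)$, $q$ and $u$ as independent unknowns. Write the momentum equation with $K^\e$ expressed through $q$, and add the equations
\[
\vartheta_t+u\cdot\nabla\vartheta+h\dv u=\Delta\vartheta-\e^{-1}\dv q,\qquad q_t+\nabla(u\cdot q+\e h\dv u)=\Delta q-\nabla\dv q .
\]
At a unit frequency, the principal symbol of this second-order system acts by $-1$ on $\vartheta$ and on the transversal part of $q$, and by $-\mu/\rho$ on the transversal part of $u$. On the longitudinal parts of $(q,u)$ it acts by
\[
\begin{pmatrix}0&\e h\\-\e h/\rho&-\nu/\rho\end{pmatrix}.
\]
All eigenvalues have negative real part, so the system is parabolic in the sense of Petrovskii. Such quasilinear systems have unique smooth local solutions, which persist while they remain bounded in $C^2$ with values in a compact subset of the state space \cite[Chapter 15, \S8]{Tay}. Finally, $e=q-\e\nabla\vartheta$ satisfies $e_t+\nabla(u\cdot e)=\Delta e$ and vanishes initially. Thus $e=0$, and we recover \eqref{nsk}.
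\end{proof}

\section{Proof of Theorem \ref{main}}\label{s:proof}

Theorem \ref{main} follows from Proposition \ref{p:app} and from a stability theorem that makes no reference to an interface. Fix $C_0>0$ and a compact set $\mathcal K\subset\cI$. We say that a smooth pair $(\varrho,\Xa)$ is \emph{admissible of order $m$} if $\Xa(0,y)=y$, $\Xa-y$ is periodic, and on $[0,T]$
\begin{equation}\label{adm}
\left\{\begin{aligned}
&\det\nabla\Xa\ge C_0^{-1},\qquad\varrho/\det\nabla\Xa\in\mathcal K,\qquad\|\cN[\Xa]\|\le C_0\e^m,\\
&\big\|(\e\partial_y)^\alpha(\varrho,\nabla\Xa,\Xa_t,\nabla\Xa_t)\big\|_{L^\infty}\le C_0\qquad(|\alpha|\le m).
\end{aligned}\right.
\end{equation}
Each $\Xa(t)$ is then a local diffeomorphism homotopic to the identity, and hence a diffeomorphism of $\T$.

\begin{Theorem}\label{stab}
Assume \eqref{H1}. For every $M\ge4$ there is $m=m(M,d)\ge M+1$ with the following property. Given $C_0,\mathcal K,T$, there is $\e_0>0$ such that, if $\e\le\e_0$, if $(\varrho,\Xa)$ is admissible of order $m$, and if the smooth data satisfy
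\[
\rho^\e(0)=\varrho,\qquad\|u^\e(0)-\Xa_t(0)\|_{C^m}\le C_0\e^m,
\]
then the solution of \eqref{nsk} exists on $[0,T]$ and
\begin{equation}\label{close}
\|X^\e-\Xa\|_{C^M}+\|X^\e_t-\Xa_t\|_{C^M}\le\e^M\qquad(0\le t\le T).
\end{equation}
\end{Theorem}

\subsection{Uniform estimates for the error system}

In this subsection, $(\rho,u)$ denotes a smooth solution of the continuity equation, not the solution of \eqref{ns}. We write $D=\partial_t+u\cdot\nabla$ and $h=h(\rho)$. The continuity equation gives $D\Theta(\rho)=-h\dv u$, so $q=\e\nabla\Theta(\rho)$ satisfies
\begin{equation}\label{qeq}
Dq=-\e\nabla(h\dv u)-(\nabla u)^Tq .
\end{equation}

\begin{Lemma}\label{l:energy}
Suppose that $\rho$ takes values in a compact subset of $\cI$ and that $|\nabla u|+|\e\nabla\rho|\le C_1$. Let the smooth vector fields $w,p$ satisfy
\begin{equation}\label{wp}
\left\{\begin{aligned}
Dp&=\e\nabla(h\dv w)+\e\dv G_1+g_1,\\
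\rho Dw&=\dv\big(S(\rho,\nabla w)-h\,(\e\dv p)\,\Id+G_2\big)+g_2 .
\end{aligned}\right.
\end{equation}
There is $\eta>0$, independent of $\e$, such that
\[
\cE=\frac12\int(\rho|w|^2+|p|^2)\,dx-\eta\e\int\rho\,w\cdot p\,dx
\]
is uniformly equivalent to $\|w\|^2+\|p\|^2$ and satisfies
\begin{equation}\label{en}
\cE'+c\big(\|\nabla w\|^2+\|\e\nabla p\|^2\big)\le C\Big(\cE+\|\e\curl p\|^2+\|G\|^2+\cE^{1/2}\|g\|\Big),
\end{equation}
where $G=(G_1,G_2)$ and $g=(g_1,g_2)$.
\end{Lemma}

\begin{proof}
Let $\cE_0=\frac12\int(\rho|w|^2+|p|^2)$. Test the two equations with $p$ and $w$, respectively. The terms $\int h\dv w\,\e\dv p$ cancel, and \eqref{korn} gives
\begin{equation}\label{en1}
\cE_0'+c\|\nabla w\|^2\le C\cE_0+\|G_1\|\,\|\e\nabla p\|+\|G_2\|\,\|\nabla w\|+C\cE_0^{1/2}\|g\| .
\end{equation}
Next, the continuity equation and \eqref{wp} give
\begin{align*}
\frac d{dt}\,\e\int\rho\,w\cdot p={}&\int h\,(\e\dv p)^2-\int\big(S(\rho,\nabla w)+G_2\big):\e\nabla p\\
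&-\int\big(h\dv w\,\Id+G_1\big):\e^2\nabla(\rho w)+\e\int(g_2\cdot p+\rho\,w\cdot g_1).
\end{align*}
We have $\|\e^2\nabla(\rho w)\|\le C(\|w\|+\|\nabla w\|)$ and $\|\nabla p\|^2=\|\dv p\|^2+\|\curl p\|^2$. Since $h\ge c$, Young's inequality yields
\begin{equation}\label{en2}
\frac d{dt}\,\e\int\rho\,w\cdot p\ge c\|\e\nabla p\|^2-C\Big(\|\nabla w\|^2+\cE_0+\|\e\curl p\|^2+\|G\|^2+\cE_0^{1/2}\|g\|\Big).
\end{equation}
Subtract $\eta$ times \eqref{en2} from \eqref{en1}. For small $\eta$, the term $C\eta\|\nabla w\|^2$ is absorbed and $\frac12\cE_0\le\cE\le2\cE_0$. One more use of Young's inequality gives \eqref{en}.
\end{proof}

\begin{Lemma}\label{l:lin}
Let $(\varrho,\Xa)$ be admissible of order at least $2$, and let $T'\le T$. If $Y$ is smooth, $Y(0)=0$, and
\[
\varrho Y_{tt}-\dv\big(\cT'[\Xa]Y\big)=f+\dv G_0\qquad\text{on }[0,T'],
\]
then
\[
\sup_{[0,T']}\big(\|Y\|_{H^1}^2+\|Y_t\|^2\big)\le C\Big(\|Y_t(0)\|^2+\int_0^{T'}\big(\|f\|^2+\|G_0\|^2\big)\,dt\Big).
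\]
\end{Lemma}

\begin{proof}
We use the variable $x=\Xa(t,y)$. Let $\rho,u,q$ and $\sigma^\e$ be the density, the velocity, the field $\hat q$ and the stress $\hat\sigma$ of $\Xa$, as functions of $x$. The continuity equation and \eqref{qeq} hold exactly. By \eqref{adm},
\begin{equation}\label{bd}
|\nabla u|+|\e\nabla^2u|+|q|+|\e\nabla q|+|\sigma^\e|\le C .
\end{equation}
Define $\xi$ by $\xi(t,\Xa(t,y))=Y(t,y)$, and put $w=D\xi$, which corresponds to $Y_t$.

Let $\dot\delta$ denote the derivative of a quantity with respect to $X$ in the direction $Y$, taken at fixed $y$ and then expressed in the variable $x$. It commutes with $D$, and $\dot\delta(\partial_jf)=\partial_j\dot\delta f-\partial_j\xi_k\,\partial_kf$. Hence
\[
\dot\delta\rho=-\rho\dv\xi,\qquad\dot\delta(\nabla u)=\nabla w-\nabla u\nabla\xi,\qquad p:=-\dot\delta q=\e\nabla(h\dv\xi)+(\nabla\xi)^Tq .
\]
The second and third derivatives of $\xi$ cancel in the curl of $p$:
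\begin{equation}\label{curl}
\partial_ip_j-\partial_jp_i=\partial_j\xi_k\,\partial_iq_k-\partial_i\xi_k\,\partial_jq_k,\qquad\text{so}\qquad|\e\curl p|\le C|\nabla\xi| .
\end{equation}

Identity \eqref{qeq} holds for every motion $X$, so we may apply $\dot\delta$ to it. This gives the first equation of \eqref{wp}, with
\begin{align*}
G_1&=-\big(h\tr(\nabla u\nabla\xi)+\rho h'\dv\xi\dv u\big)\Id,\\
g_1&=-(\nabla\xi)^T\e\nabla(h\dv u)+(\nabla w-\nabla u\nabla\xi)^Tq-(\nabla u)^Tp .
\end{align*}
For the momentum equation, note that
\[
\cT'[\Xa]Y=\Big(\dot\delta\sigma^\e+\sigma^\e\big(\dv\xi\,\Id-(\nabla\xi)^T\big)\Big)\cof F,\qquad\dot\delta(\e\dv q)=-\e\dv p-\tr(\e\nabla q\,\nabla\xi).
\]
By \eqref{bd},
\[
\dot\delta\sigma^\e=S(\rho,\nabla w)-h(\e\dv p)\Id+O(|\nabla\xi|+|p|).
\]
Piola's identity now turns the equation for $Y$ into the second equation of \eqref{wp}. Altogether,
\[
|G_1|+|G_2|\le C(|\nabla\xi|+|p|+|G_0|),\qquad|g_1|+|g_2|\le C(|\nabla\xi|+|\nabla w|+|p|+|f|).
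\]
Finally, $D\nabla\xi=\nabla w-\nabla\xi\nabla u$ implies
\[
\frac d{dt}\|\nabla\xi\|^2\le C\|\nabla\xi\|^2+2\|\nabla\xi\|\,\|\nabla w\| .
\]
We add this to \eqref{en}, use \eqref{curl}, and absorb the terms that are linear in $\|\nabla w\|$. The result is
\[
\frac d{dt}\big(\cE+\|\nabla\xi\|^2\big)\le C\big(\cE+\|\nabla\xi\|^2+\|f\|^2+\|G_0\|^2\big).
\]
At $t=0$ we have $\xi=0$ and $p=0$. Gronwall's inequality and $Y=\int_0^tY_t$ complete the proof.
\end{proof}

\begin{Lemma}\label{l:high}
Let $k\ge1$, and let $(\rho,u)$ be a smooth solution of \eqref{nsk} on $[0,T']\subset[0,T]$, with $\rho$ in a fixed compact subset of $\cI$. Put $U=(q,u)$, and suppose that
\[
|u|+|\nabla u|+|q|+|\e\nabla q|\le C_1,\qquad\|U(0)\|_{H^k}\le C_1\e^{-k}.
\]
Then $\|U\|_{H^k}\le C\e^{-4(k+1)}$ on $[0,T']$.
\end{Lemma}

\begin{proof}
Put $\Lambda_j=1+\|U\|_{H^j}$. We use Moser's product and composition estimates, and the commutator estimate
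\[
\|[\partial^\alpha,f]g\|\le C\big(\|\nabla f\|_{L^\infty}\|g\|_{H^{k-1}}+\|f\|_{H^k}\|g\|_{L^\infty}\big),\qquad|\alpha|=k .
\]
Since $\nabla\Theta(\rho)=q/\e$, every smooth function $\Psi$ satisfies $\|\nabla\Psi(\rho)\|_{L^\infty}\le C\e^{-1}$ and $\|\Psi(\rho)\|_{H^{k+1}}\le C\e^{-1}\Lambda_k$. The total stress $\sigma^\e=S-P\Id+K^\e$ is bounded, and $\|\sigma^\e\|_{H^k}+\|\sigma^\e/\rho\|_{H^k}\le C\e^{-1}\Lambda_{k+1}$.

For $|\alpha|=k$, let $w=\partial^\alpha u$ and $p=-\partial^\alpha q$, so that $\curl p=0$. Apply $\partial^\alpha$ to \eqref{qeq} and to $Du=\dv(\sigma^\e/\rho)-\sigma^\e\nabla\rho^{-1}$. We obtain \eqref{wp} with
\begin{align*}
G_1&=\big([\partial^\alpha,h]\dv u\big)\Id,\qquad g_1=[\partial^\alpha,u\cdot\nabla]q+\partial^\alpha\big((\nabla u)^Tq\big),\\
G_2&=\rho\,\partial^\alpha(\sigma^\e/\rho)-S(\rho,\nabla w)+h(\e\dv p)\Id,\\
g_2&=-\partial^\alpha(\sigma^\e/\rho)\nabla\rho-\rho\,\partial^\alpha(\sigma^\e\nabla\rho^{-1})-\rho[\partial^\alpha,u\cdot\nabla]u .
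\end{align*}
Up to bounded factors, $G_2$ consists of commutators $[\partial^\alpha,\Psi(\rho)]$ applied to $\nabla u$ or $\e\nabla q$, and of $\partial^\alpha$ applied to a smooth function of $(\rho,q)$. Therefore
\[
\|G_1\|+\|G_2\|\le C\e^{-1}\Lambda_k,\qquad\|g_1\|+\|g_2\|\le C\e^{-2}\Lambda_{k+1}.
\]
Summing \eqref{en} over $\alpha$, we find a functional $\cE_k$, equivalent to $\|\nabla^kU\|^2$, such that
\[
\cE_k'+c\e^2\|\nabla^{k+1}U\|^2\le C\e^{-2}\Lambda_k\Lambda_{k+1}.
\]
Since $\|U\|\le C$, interpolation bounds the right side by $C\e^{-2}(1+\|\nabla^{k+1}U\|)^{2-1/(k+1)}$. Young's inequality gives $\cE_k'\le C\e^{-8(k+1)}$, and we integrate in time.
\end{proof}

\subsection{Proof of Theorem \ref{stab}}

Let $l=4(M+d)$. The integer $m\ge l+d+1$ will be fixed below. For $Y=X^\e-\Xa$, put
\[
Z_0(t)=\sup_{[0,t]}\big(\|Y\|+\|Y_t\|\big),\qquad Z_M(t)=\sup_{[0,t]}\big(\|Y\|_{C^M}+\|Y_t\|_{C^M}\big).
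\]
Both are $O(\e^m)$ at $t=0$. Suppose that $t\le T$, $t<T^\e$, and
\begin{equation}\label{boot}
Z_0(t)\le\e^{m-1},\qquad Z_M(t)\le\e^M .
\end{equation}

For small $\e$, \eqref{adm} and \eqref{boot} imply the hypotheses of Lemma \ref{l:high} on $[0,t]$, with $k=l+d$. Hence $\|u^\e\|_{C^l}\le C\e^{-4(k+1)}$. Differentiate the equation $X^\e_t=u^\e(t,X^\e)$ in $y$. Each derivative of $X^\e$ solves a linear ordinary differential equation with the bounded coefficient $\nabla u^\e$. Its source is a polynomial in lower derivatives of $X^\e$ and in derivatives of $u^\e$. By induction and \eqref{adm},
\[
\|Y\|_{H^l}+\|Y_t\|_{H^l}\le C\e^{-4\omega}
\]
for an exponent $\omega$ that depends only on $M$ and $d$, and not on $m$.

Since $l/4>M+d/2$, we have $\|f\|_{C^M}\le C\|f\|^{3/4}\|f\|_{H^l}^{1/4}$. Consequently,
\begin{equation}\label{interp}
Z_M\le C\e^{-\omega}Z_0^{3/4}.
\end{equation}
By \eqref{jet} and Taylor's formula, the remainder in \eqref{err} satisfies $|Q|\le CZ_M^2$. Lemma \ref{l:lin} then gives
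\begin{equation}\label{Z0}
Z_0\le C\big(\e^m+\e^{-2\omega}Z_0^{3/2}\big).
\end{equation}

We now choose $m\ge l+d+1$ so large that
\[
\tfrac32(m-1)-2\omega\ge m,\qquad\tfrac34(m-1)-\omega\ge M+1 .
\]
Then \eqref{boot}--\eqref{Z0} give $Z_0\le C\e^m$ and $Z_M\le C\e^{M+1}$. For small $\e$, this improves both inequalities in \eqref{boot} by a factor $\frac12$. By continuity, \eqref{boot} holds for all $t\le T$ with $t<T^\e$. Lemma \ref{l:high} and Proposition \ref{p:local} now show that $T^\e>T$, and \eqref{close} follows.\qed

\subsection{Proofs of Theorem \ref{main} and Corollary \ref{cor}}

\begin{proof}[Proof of Theorem \ref{main}]
Let $m=m(4,d)$ and $m_0=m+1$. Take $\Xa$ from Proposition \ref{p:app} with $k=m$, and put $u_0^\e=\Xa_t(0)$. Then $\|u_0^\e-u(0)\|_{L^\infty}\le C\e$. By \eqref{pt} and Proposition \ref{p:layer}, the pair $(\rho_0^\e,\Xa)$ is admissible of order $m$ for small $\e$. By \eqref{data} and \eqref{jet}, replacing $\rho_0^\e$ by $\varrho=\rho^\e(0)$ changes $\cN[\Xa]$ by $O(\e^{m_0-1})$. So $(\rho^\e(0),\Xa)$ is also admissible of order $m$, after enlarging $C_0$ and $\mathcal K$. Theorem \ref{stab} gives existence on $[0,T]$, and \eqref{close} with $M=4$.

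It follows that $X^\e-X^0$ and $X^\e_t-X^0_t$ are $O(\e)$. Since $u$ is Lipschitz in $x$, this proves \eqref{m1}.

Up to errors $O(\e^2)$, the functions $\rho^\e\circ X^\e$ and $\nabla u^\e\circ X^\e$ equal $\rho_0^\e/\det\nabla\Xa$ and $\nabla\Xa_t(\nabla\Xa)^{-1}$. These belong to $\cA$ and have outer parts $\rho\circ X^0$ and $\nabla u\circ X^0$. The first one has inner part $R$. Thus \eqref{pt} gives \eqref{m3}, and also
\[
|\rho^\e\circ X^\e-\rho\circ X^0|+|\nabla u^\e\circ X^\e-\nabla u\circ X^0|\le C_j\big(\e+\langle\phi/\e\rangle^{-j}\big).
\]
Let $x=X^\e(t,y)$ and $x'=X^0(t,y)$. Then $|x-x'|\le C\e$, and $\dist(x',\Gamma(t))$ is comparable to $|\phi(y)|$. If $\dist(x,\Gamma(t))\le2C\e$, then \eqref{m2} holds because all its terms are bounded. Otherwise, the segment from $x$ to $x'$ lies in one phase, where $\rho$ and $\nabla u$ are smooth. So \eqref{m2} holds in this case too. Integration gives the $L^p$ bounds.

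For the lower bounds, note that \eqref{adm} and \eqref{close} give $|\nabla\rho^\e|+|\nabla^2u^\e|\le C/\e$. Consider the segments from $x-\theta\e N$ to $x+\theta\e N$, with $x\in\Gamma(t)$ and a small fixed $\theta>0$. On each of them, $\rho^\e$ oscillates by at most $C\theta$. Near a point where $[\rho]\ne0$, we therefore have $|\rho^\e-\rho|\ge c$ on one half of each segment. These halves fill a set of measure at least $c\e$, which proves the first lower bound.

If $[\nabla u]\ne0$ at $x$, then $[\partial_Nu]\ne0$, and
\[
u(x+\theta\e N)+u(x-\theta\e N)-2u(x)=\theta\e[\partial_Nu]+O(\e^2).
\]
The same second difference of $u^\e$ is at most $C\theta^2\e$. For small $\theta$, this proves the second lower bound.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
(i) Let $q^\e=\e\nabla\Theta(\rho^\e)$. Since $\dv\Phi=0$, the left side equals $\int q^\e\otimes q^\e:\nabla\Phi\,dx$. By \eqref{close}, Proposition \ref{p:app} and Lemma \ref{l:calc}(a),
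\[
q^\e\circ X^\e=\chi\,\big(N\partial_\zeta\Theta(R)\big)(t,\pi y,\phi/\e)+O(\e).
\]
We change variables to $y=s+\e zn(s)$, using $\det\nabla X^\e=R_0/R+O(\e\langle z\rangle)$ and the rapid decay of $R_z$. The integral becomes
\[
\e\int_\Gamma\Big(\int_{\mathbb R}\frac{R_0}R\big(\partial_\zeta\Theta(R)\big)^2dz\Big)\,N\cdot\nabla\Phi\big(X^0(t,s)\big)N\,ds+O(\e^2).
\]
The inner integral is $a\gamma$. Moreover, $a\,ds=dS$ and $N\cdot\nabla\Phi\,N=-\dv_{\Gamma(t)}\Phi$. This proves (i).

(ii) The left side equals $\int\rho^\e(0)\big(\psi(\rho^\e\circ X^\e)-\psi(\rho^\e(0))\big)\,dy$. By \eqref{pt}, the integrand vanishes for $|\phi|\ge z_0\e$, where $z_0$ is a sufficiently large constant. On the remaining set we apply \eqref{m3}.
\end{proof}

\appendix
\section{Derivation of the layer equation and of the correctors}\label{app}

We prove Proposition \ref{p:app}. Throughout, $\varrho=\rho_0^\e$. If $X\in y+\cA^1$ and the quantities \eqref{jet} stay in a compact part of the domain of $\cT$, then $\cT[X]\in\cA$. Its inner part depends only on $R_0$ and $F^{\rm i}$. The term of order $\e^{-1}$ in $\cN[X]$ is $-\e^{-1}\partial_z(\cT^{\rm i}n)$, so we first compute $\cT^{\rm i}n$.

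\medskip\noindent\textbf{Step 1: the traction in the layer.}
Let $F^{\rm i}=\nabla_\Gamma X^0+b\otimes n$, where $b\in\cS$ and $b\cdot N\ge c$. The vector $(\cof F^{\rm i})n$ depends only on the tangential part of $F^{\rm i}$, so it equals $aN$. Hence $\det F^{\rm i}=a\,b\cdot N$. Put
\[
R_b=\frac{R_0}{a\,b\cdot N},\qquad\beta_b=\frac{b_t-Ab}{b\cdot N}.
\]
Then $\hat\rho^{\,\rm i}=R_b$, and
\begin{equation}\label{L}
F_t^{\rm i}(F^{\rm i})^{-1}=A+\beta_b\otimes N,\qquad\tr A+\beta_b\cdot N=-\partial_tR_b/R_b .
\end{equation}
The first identity holds because both sides agree on the tangent space of $\Gamma(t)$ and on $b$. The second is Jacobi's formula for the derivative of a determinant.

Since $(F^{\rm i})^{-T}n=(aR_b/R_0)N$, the operator $\e F^{-T}\nabla$ acts on inner parts as $N\partial_\zeta$, with $\partial_\zeta$ defined from $R_b$. Therefore $\hat q^{\,\rm i}=N\partial_\zeta\Theta(R_b)$, and the capillary traction is $\mathcal C[R_b]N$. We conclude that $\cT^{\rm i}n=a\,\Sigma[b]$, where
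\begin{equation}\label{Sigma}
\left\{\begin{aligned}
\Sigma[b]\cdot N&=-\frac{\nu(R_b)}{R_b}\,\partial_tR_b-2\mu(R_b)\tr A-P(R_b)+\mathcal C[R_b],\\
\Sigma[b]^{\tan}&=\mu(R_b)\big(\beta_b^{\tan}+A^TN\big).
\end{aligned}\right.
\end{equation}
The superscript $\tan$ denotes the component orthogonal to $N$. The normal component of the equation $\Sigma[b]=\tau$ is exactly \eqref{layer}.

\medskip\noindent\textbf{Step 2: the leading order.}
Let $R$ be given by Proposition \ref{p:layer}. Define $\beta\in\cS$, and then $b\in\cS$, by
\[
\beta=-\Big(\frac{R_t}R+\tr A\Big)N+\frac{\tau^{\tan}}{\mu(R)}-A^TN,\qquad b_t=(A+\beta\otimes N)b,\quad b|_{t=0}=n .
\]
The matrix $F^{\rm i}=\nabla_\Gamma X^0+b\otimes n$ solves $F^{\rm i}_t=(A+\beta\otimes N)F^{\rm i}$ with $F^{\rm i}(0)=\Id$. Hence $\det F^{\rm i}=R_0/R$. It follows that $b\cdot N\ge c$, $R_b=R$, $\beta_b=\beta$ and $\Sigma[b]=\tau$.

By the continuity equation and the relation $\tau=\sigma N$, the limits $\beta^\pm$ are the traces of $\nabla u\,N$. So $b^\pm$ and the traces of $\partial_nX^0$ solve the same ordinary differential equation with the same initial value, and they coincide.

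Lemma \ref{l:calc}(c), applied to $X^0-y$ and $b-n$, gives $X^1\in y+\cA^1$ with $X^1(0)=y$, $(\nabla X^1)^{\rm o}=\nabla X^0$ and $(\nabla X^1)^{\rm i}=F^{\rm i}$. Moreover, $X^1-X^0$ and $X^1_t-X^0_t$ are $O(\e)$. The outer parts of $\varrho X^1_{tt}$ and $\cT[X^1]$ satisfy the Lagrangian form of \eqref{ns}, and $\cT[X^1]^{\rm i}n=a\tau$ is independent of $z$. By Lemma \ref{l:calc}(b),
\[
\cN[X^1]\in\e\mathcal R .
\]

\medskip\noindent\textbf{Step 3: the linearized layer problem.}
Let $\Sigma'[b]$ be the derivative of $\Sigma$ at the profile $b$ of Step 2. We claim that for every $f\in\cS$ there is $\dot b\in\cS$ with
\begin{equation}\label{linlayer}
\Sigma'[b]\,\dot b=f,\qquad\dot b|_{t=0}=0 .
\end{equation}
By \eqref{Sigma}, the normal component of \eqref{linlayer} is a scalar linear equation for the variation $\dot R$ of $R_b$. It is uniformly parabolic, with coefficients in $\cS$. Lemma \ref{l:par} gives a solution $\dot R\in\cS$ with $\dot R(0)=0$. Define
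\[
\dot\beta=-\Big(\frac{\dot R}R\Big)_tN+\frac{f^{\tan}-\mu'(R)\dot R\,(\beta^{\tan}+A^TN)}{\mu(R)},
\]
and let $\dot b\in\cS$ solve
\[
\dot b_t=(A+\beta\otimes N)\dot b+(b\cdot N)\dot\beta,\qquad\dot b|_{t=0}=0 .
\]
The last equation says that the variation of $\beta_b$ in the direction $\dot b$ is $\dot\beta$. By the second identity in \eqref{L} and the zero initial values, the variation of $R_b$ is then $\dot R$. Both components of \eqref{linlayer} follow from \eqref{Sigma}.

\medskip\noindent\textbf{Step 4: correctors of all orders.}
Let $k\ge1$, and suppose that we have found $X^k\in X^1+\e\cA^1$ with $X^k(0)=y$ and
\[
\cN[X^k]=\e^k(g-\dv G),\qquad g,G\in\cA .
\]
For $Y\in\cA^1$, Taylor's formula and \eqref{jet} give
\begin{equation}\label{step}
\cN[X^k+\e^kY]\in\e^k\Big(\varrho Y_{tt}+g-\dv\big(\cT'[X^1]Y+G\big)\Big)+\e^{k+1}\mathcal R .
\end{equation}
The capillary terms have zero outer part. So if $Y$ has outer part $Y^0$, then
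\[
(\cT'[X^1]Y)^{\rm o}=\mathbb A\nabla Y^0_t+\mathbb B\nabla Y^0,
\]
with $\mathbb A$ as in Section \ref{s:prelim} and a fixed piecewise smooth tensor $\mathbb B$. We take $Y^0$ from Lemma \ref{l:trans}, with the sources $g^{\rm o}$ and $G^{\rm o}$. Let $\dot\tau(t,s)$ be the common trace of $\Pi n$ on $\Gamma$.

If $(\nabla Y)^{\rm i}=\nabla_\Gamma Y^0+\dot b\otimes n$, then by linearity and Step 1,
\[
(\cT'[X^1]Y)^{\rm i}n=a\,\Sigma'[b]\,\dot b+f_0,
\]
where $f_0\in\cS$ is the contribution of $\nabla_\Gamma Y^0$. By Step 3, we can choose $\dot b\in\cS$ with $\dot b(0)=0$ such that
\begin{equation}\label{match}
a\,\Sigma'[b]\,\dot b+f_0+G^{\rm i}n=\dot\tau .
\end{equation}
As $z\to\pm\infty$, the derivatives in $z$ disappear from \eqref{match}, which becomes
\[
\Big(\mathbb A\,\partial_t\big(\nabla_\Gamma Y^0+\dot b^\pm\otimes n\big)+\mathbb B\big(\nabla_\Gamma Y^0+\dot b^\pm\otimes n\big)+G^{\rm o}\Big)n=\dot\tau
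\]
on the corresponding side of $\Gamma$. Since $\mathbb A_{nn}$ is invertible, this is a linear ordinary differential equation for $\dot b^\pm$. By the definition of $\dot\tau$, the trace of $\partial_nY^0$ solves the same equation. Both vanish at $t=0$, so they are equal.

Lemma \ref{l:calc}(c) now provides $Y\in\cA^1$ with $Y(0)=0$ and with the prescribed outer and inner parts. By \eqref{trans}, \eqref{match} and Lemma \ref{l:calc}(b), the bracket in \eqref{step} belongs to $\e\mathcal R$. Thus $X^{k+1}=X^k+\e^kY$ satisfies the induction hypothesis at order $k+1$.

Finally, the elements of $\mathcal R$ are $O(\e^{-1})$ in $L^\infty$, and $X^{k+1}-X^1\in\e\cA^1$. Therefore $\Xa=X^{k+1}$ has all the properties stated in Proposition \ref{p:app}.\qed

\end{document}
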